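\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Otil}{\tilde{O}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\sd}{\mathbin{\triangle}}

\title{Fully Dynamic Exact Edge Connectivity in Polylogarithmic Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the exact edge connectivity of an unweighted $n$-vertex graph can be maintained under edge insertions and deletions in $\poly(\log n)$ worst-case time per update. The algorithm is randomized, permits parallel edges, and places no restriction on the value of the edge connectivity. The best previous bounds were $\Otil(n^{12/13})$ for simple graphs and $\Otil(n^{3/2})$ for multigraphs. Our result also settles a question of Goranci, Henzinger, Nanongkai, Saranurak, Thorup and Wulff-Nilsen [SODA'23], who asked whether polylogarithmic update time is possible for a $(1+\eps)$-approximation.
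\end{abstract}

\section{Introduction}

The edge connectivity $\lambda$ of an undirected, unweighted graph with $n$ vertices and $m$ edges is the size of its smallest cut. It can be computed in $\Otil(m)$ time\footnote{The notation $\Otil(\cdot)$ suppresses factors polynomial in $\log n$.} \cite{Kar00,KT19}. In the \emph{fully dynamic} problem, edges are inserted and deleted one at a time, and $\lambda$ must be reported after every update.

Thorup \cite{Tho07} solved this problem in $\Otil(\poly(\lambda)\sqrt n)$ time per update. The first algorithms that beat recomputation for every $\lambda$ are due to Goranci, Henzinger, Nanongkai, Saranurak, Thorup and Wulff-Nilsen \cite{GHN23}. For simple graphs they obtained $\Otil(n)$ worst-case update time with randomization, and $\Otil(m^{1-1/31})$ amortized update time without it. Kenneth-Mordoch and Krauthgamer \cite{KK26} recently reduced the randomized bound to $\Otil(n^{12/13})$ and gave a bound of $\Otil(n^{3/2})$ for multigraphs. Subpolynomial update time has been known only at the two ends of the range: when $\lambda\le 2^{O(\log^{3/4-c}n)}$ for a constant $c>0$ \cite{EHL26}, and in simple graphs of minimum degree $n^{1-o(1)}$ \cite{KK25}.

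In this paper we obtain polylogarithmic update time for the whole range.

\begin{theorem}\label{thm:main}
Let $G$ be an undirected, unweighted $n$-vertex multigraph that has $m$ edges initially and at most $\poly(n)$ edges at all times. After $\Otil(n+m)$ preprocessing time, a randomized algorithm can maintain the exact edge connectivity of $G$ in $\poly(\log n)$ worst-case time per edge insertion or deletion. Each answer is correct with high probability.
\end{theorem}

The bound is optimal up to the exponent of the logarithm, since deciding whether a dynamic graph is connected already requires $\Omega(\log n)$ time per operation \cite{PD06}. As in \cite{GHN23}, the algorithm withstands an \emph{adaptive} adversary who sees the reported values. Against an \emph{oblivious} adversary it can also list the edges of a minimum cut in $\Otil(\lambda)$ time.

Goranci et al.\ \cite{GHN23} closed with two questions: whether their exact bounds can be improved, and whether a $(1+\eps)$-approximation can be maintained in $\poly(\log n,1/\eps)$ time. Theorem~\ref{thm:main} answers both. By standard sampling, the second answer extends to weighted graphs, where the previous bound was $n^{o(1)}$ \cite{EHL26}.

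\begin{corollary}\label{cor:weighted}
Let $1/n\le\eps\le1/2$. In a graph with positive integer edge weights at most $\poly(n)$, the weight of a minimum cut can be maintained within a factor $1\pm\eps$ in $\Otil(\eps^{-2})$ worst-case time per insertion or deletion of a weighted edge. Each answer is correct with high probability against an oblivious adversary.
\end{corollary}

\subsection{Our Techniques}

The algorithms of \cite{GHN23,KK25,KK26} contract a simple graph of minimum degree $\delta$ to $\Otil(n/\delta)$ vertices and search the contracted graph after every update. We must avoid any such search. We start from Karger's reduction \cite{Kar00} to cuts that contain at most two edges of a spanning tree, which was also used in \cite{KK26}. Suitable trees can be maintained in a sample of the edges taken at rate $\Otil(1/\lambda)$ \cite{TK00,Tho07}. A tree then changes about once in $\lambda$ updates. Our task is therefore to process a change of the tree in $\Otil(\lambda)$ time, and an ordinary update in $\Otil(1)$ time. The obstacle is that a single change of the tree may alter most of the cuts that it defines.

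We first solve a problem on strings (Section~\ref{sec:strings}). The vertices are arranged in strings that undergo splits and concatenations, and the candidate cuts are unions of a prefix of one string and a prefix of another. It is enough to consider \emph{closed} cuts, which contain no edge of a sample taken at rate about $1/\lambda$. Such cuts have only $\Otil(\lambda)$ edges, and these can be listed from linear sketches. In the matrix indexed by pairs of prefixes, the closed cuts form a staircase of blocks. Each block has the Monge property, which is familiar from the static algorithms of \cite{MN20,GMW21}. An edge update changes the column minima of a block by a step function with $O(1)$ steps, and this gives fast ordinary updates.

The main step is to build a new staircase in $\Otil(\lambda)$ time, however long it is. We keep the strings in balanced trees, and define for a pair of tree nodes a \emph{window} that depends only on these nodes and their incident edges. We prove that every staircase can be glued from $O(\log n)$ parts of windows, and that each node needs a window with only $\Otil(1)$ other nodes. The parts are located using nested samples. The staircase for one sample stores cut sizes in the next denser sample, so its zeros form the staircase for that sample.

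Finally we pass from trees to strings (Section~\ref{sec:main}). A top tree yields strings in which every cut with two tree edges has the required form, except when one of the two edges lies in a subtree hanging from the path that holds the other. The windows identify $\Otil(1)$ such subtrees per node. We move these subtrees to a second string and apply the string data structure once more.

\subsection{Related Work}

De Vos and Christiansen \cite{dVC25} improved Thorup's bound to $\Otil(\lambda^{5.5}\sqrt n)$, and the deterministic bound of \cite{GHN23} to $\Otil(m^{11/12})$. For simple graphs, deterministic algorithms now achieve $n^{1+o(1)}$ worst-case or $\Otil(n)$ amortized update time \cite{KK26}. We do not improve the deterministic bounds.

Polylogarithmic update time was known for connectivity and $2$-edge connectivity, both amortized \cite{HK99,HLT01} and in the worst case \cite{KKM13,MPY26}. It was also known for exact edge connectivity of simple graphs under insertions only \cite{GHT18}. Jin, Sun and Thorup \cite{JST24} obtained $n^{o(1)}$ update time for $\lambda=(\log n)^{o(1)}$, and El-Hayek, Henzinger and Li \cite{EHL26} extended this to the range stated above.

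For approximation, Thorup and Karger \cite{TK00} achieved a factor $\sqrt{2+o(1)}$ in polylogarithmic amortized time. A factor $1+o(1)$ was achieved in $\Otil(\sqrt n)$ time \cite{Tho07} and later in $n^{o(1)}$ time \cite{EHL25,EHL26}. With arbitrary changes of edge weights, the exact problem needs polynomial time per operation under the OMv conjecture, by a result of Nanongkai and Saranurak (see \cite{Gor19}).

\section{Preliminaries}

Throughout, $G=(V,E)$ is a loopless multigraph with $n\ge2$ vertices and at most $M$ edges, where $n\le M\le\poly(n)$. An edge \emph{leaves} a set $S\subseteq V$ if exactly one of its endpoints is in $S$. We write $\partial(S)$ for the set of edges leaving $S$, and $d(S)=|\partial(S)|$. Thus $\lambda=\min\{d(S):\emptyset\ne S\subsetneq V\}$ and $\partial(S\sd S')=\partial(S)\sd\partial(S')$. \emph{With high probability} means with probability at least $1-n^{-c}$ for any desired constant $c$.

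Until the end of Section~\ref{sec:final}, we assume that $G$ starts without edges and undergoes $\poly(n)$ updates that are fixed in advance. A reinserted edge counts as a new edge.

\paragraph{Arrays.}
All search trees are balanced and are updated by path copying, so an operation creates a new version and leaves the old one intact. An \emph{array} is a map from a set of integer keys to integers, kept in such a tree with lazy offsets. In $O(\log n)$ worst-case time we can search for a key, add a number to a range, find a minimum in a range, shift all keys, split an array, or concatenate two arrays.

\paragraph{String Forests.}
Fix a vertex $r$. A \emph{string forest} is a forest of rooted binary trees of height $O(\log n)$ whose leaves are the vertices of $V\setminus\{r\}$. Every node carries a string. A leaf carries its vertex. An internal node carries a concatenation of the strings of its two children, each possibly reversed. A \emph{change} of the forest creates a new root above two roots, or removes a root that is not a leaf.

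A \emph{word} is a node together with one of the two directions in which its string can be read. A word $B$ that is not a leaf equals $B'B''$ for two words, called its children. Every word is a descendant of itself. We identify strings with their vertex sets, so any two words are nested or disjoint.

A \emph{segment} is a possibly empty substring of a word. For a segment $I$, we denote by $I(p,p']$ its letters in positions $p+1,\dots,p'$. Every segment is a concatenation of $O(\log n)$ words. By storing lengths, we can find these words, the position of a given vertex, or the vertex at a given position in $O(\log n)$ time.

The \emph{pivot} of a leaf is its vertex, and the pivot of $B=B'B''$ is the last letter of $B'$. The \emph{host} of a nonempty segment $I$ of a word $A$ is the lowest descendant of $A$ that contains $I$. A segment always contains the pivot of its host.

\section{Minimum Cuts in Dynamic Strings}\label{sec:strings}

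In this section we build our main data structure. It has an integer parameter $1\le\tau\le M$ and uses random edge sets
\[
E=E_0\supseteq E_1\supseteq\dots\supseteq E_L,\qquad L=\Theta(\log n).
\]
When an edge is inserted, it enters $E_1$ with probability $1/(2\tau)$. For $j\ge1$, an edge of $E_j$ enters $E_{j+1}$ with probability $1/2$. All these choices are independent. Let $\partial_j(S)=\partial(S)\cap E_j$ and $d_j(S)=|\partial_j(S)|$. For $j\ge1$, a set $S$ is \emph{$j$-closed} if $d_j(S)=0$. Unions, intersections and differences of $j$-closed sets are $j$-closed, and a $j$-closed set is also $(j+1)$-closed.

The user may start or stop \emph{watching} an ordered pair of disjoint words, provided that each word is in $\Otil(1)$ watched pairs.

\begin{theorem}\label{thm:strings}
Let $G$ and a string forest undergo $\poly(n)$ edge updates and changes that are independent of the random choices of the data structure. With high probability, the following can be maintained.
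\begin{enumerate}
\item[(a)] For each word $B$, a list of $O(\log^2n)$ \emph{special} edges, each with an endpoint in $B$. The list changes only when an edge of $E_1$ with an endpoint in $B$ is updated. If $1\le j<L$, $X$ is a $(j+1)$-closed prefix of a word $A$, and $g\in\partial_j(X)$, then $g$ is special for $A$ or for a descendant of $A$ that contains both endpoints of $g$.
\item[(b)] The minimum of $d(S)$, and a minimizer, over the $1$-closed sets $S$ that are nonempty segments or have the form $B(0,p]\cup C(0,q]$ with $p\ge1$ and $(B,C)$ watched. If there is no such set, the minimum is $\infty$.
\end{enumerate}
Updating an edge outside $E_1$ takes $\Otil(1)$ worst-case time. Any other operation takes $\Otil(\tau)$ worst-case time, and so does listing the edges that leave the minimizer. While $G$ has no edges, every operation takes $\Otil(1)$ time.
\end{theorem}

\subsection{Algorithmic Tools}

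\paragraph{Closed Sets Have Small Cuts.}
Let $\kappa=\Theta(\log n)$ be sufficiently large, and let $K=\tau\kappa$.

\begin{lemma}\label{lem:sparse}
With high probability, the following holds at all times. The set $E_L$ is empty. If a union $S$ of two segments is $j$-closed, then $d_{j-1}(S)\le K$, and $d_{j-1}(S)\le\kappa$ when $j\ge2$.
\end{lemma}
\begin{proof}
An edge lies in $E_L$ with probability at most $2^{-L}$. There are $\poly(n)$ choices of a time and a set $S$, and they do not depend on the samples. Given $E_{j-1}$, a set that exceeds its bound is $j$-closed with probability at most $e^{-\kappa/2}$. Take a union bound.
\end{proof}

\paragraph{Listing the Edges of a Cut.}
We use a variant of the linear sketches of \cite{AGM12,KKM13}.

\begin{lemma}\label{lem:sketch}
With $\Otil(1)$ time per edge update and $\Otil(K)$ time per change, we can support the following query in $\Otil(K)$ time: given two disjoint segments whose union $S$ is $j$-closed, list $\partial_{j-1}(S)$. With high probability, all possible queries are answered correctly at all times.
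\end{lemma}
\begin{proof}
Give each edge a random label of $\Theta(\log n)$ bits. In each of $\Theta(\log n)$ repetitions, assign the edge to a random one of $2K$ buckets. The sketch of $S$ records, for each level $i$, repetition and bucket, the XOR of the labels of the edges of $\partial_i(S)$ in that bucket. Only nonzero entries are stored. The sketch of a disjoint union is the XOR of the sketches of its parts. We store the sketch of every node, so an edge update alters $\Otil(1)$ entries.

A query combines $O(\log n)$ stored sketches and outputs the edges whose labels occur as entries at level $j-1$. By Lemma~\ref{lem:sparse} we have $d_{j-1}(S)\le K$. So with high probability each edge of $\partial_{j-1}(S)$ is alone in its bucket in some repetition, and no bucket with two or more of these edges yields a valid label. Take a union bound over all times and sets.
\end{proof}

For the rest of the section we assume that the events of these two lemmas hold.

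\paragraph{Monge Matrices under Unit Updates.}
Let $a$ and $b$ be arrays with nonempty key sets $P,Q\subseteq\{0,\dots,n\}$, and let $\Pi$ be a multiset of points in $\{0,\dots,n\}^2$. Let $\nu(p,q)$ be the number of points $(x,y)\in\Pi$ with $x\le p$ and $y\le q$. Consider the matrix
\begin{equation}\label{eq:monge}
\varphi(p,q)=a(p)+b(q)-2\nu(p,q),\qquad (p,q)\in P\times Q.
\end{equation}
The tree of thresholds in the next proof is a known device \cite{OvL81,MNW18}. A related problem with unit updates is solved in \cite{BGHK07}.

\begin{lemma}\label{lem:monge}
Given $a$, $b$ and $\Pi$, we can build in $\Otil(1+|\Pi|)$ time a data structure that supports each of the following in $\Otil(1)$ worst-case time: add $\pm1$ to a suffix of $a$ or of $b$; insert or delete a point; return a minimum entry of $\varphi$ and its position.
\end{lemma}
\begin{proof}
We store the number of points in every dyadic rectangle that contains any, so $\nu$ can be evaluated in $\Otil(1)$ time. For $p\in P$ and $0\le q\le n$, let $F(p,q)=a(p)-2\nu(p,q)$. For a set $U$ that meets $P$, let $\mu_U(q)=\min_{p\in U\cap P}F(p,q)$, and write $\mu=\mu_P$. Then
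\begin{equation}\label{eq:mono}
\mu_{U'}-\mu_U\text{ is non-increasing in $q$ whenever }\max U<\min U'.
\end{equation}
Indeed, let $x=\max U$. The quantity $F(p,q)+2\nu(x,q)$ is non-decreasing in $q$ for $p\le x$ and non-increasing for $p>x$, and taking minima preserves both properties.

Consider each dyadic interval $U$ that contains the first coordinate of a point and whose two halves both meet $P$. By \eqref{eq:mono}, one threshold on $q$ determines which half attains $\mu_U(q)$, and we store this threshold. To evaluate $\mu_U(q)$ for a dyadic interval $U$, we descend according to the thresholds, or into the only half that meets $P$. We stop at an interval that is a single row or contains no first coordinate of a point. There $\nu(\cdot,q)$ is constant, so a range minimum in $a$ gives the answer and a row attaining it. This takes $\Otil(1)$ time.

The $\Otil(|\Pi|)$ thresholds are computed bottom-up by binary search. We also store the array $b+\mu$, whose minimum is the minimum of $\varphi$. Since $\mu$ changes only at second coordinates of points, this array is obtained from $b$ by $|\Pi|+1$ range additions.

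An update of $b$ is a range addition to $b+\mu$. Any other update adds an integer $c$ with $|c|\le2$ to $F(p,q)$ for all $p\ge x$ and $q\ge y$, for some $x$ and $y$. In a dyadic interval that does not contain $x$, all rows change in the same way, so its threshold remains valid. We recompute the thresholds of the $O(\log n)$ intervals containing $x$, bottom-up.

It remains to update $b+\mu$. For $q<y$ nothing changes. Let $\Delta=\mu_{[x,n]}-\mu_{[0,x)}$ before the update. For $q\ge y$, the value $\mu(q)$ increases by
\[
\min\{0,\Delta(q)+c\}-\min\{0,\Delta(q)\}.
\]
By \eqref{eq:mono} this is monotone in $q$, and it takes at most three values. If one of the two row sets misses $P$, the increase is constant instead. We find the steps by binary search, evaluating $\mu$ in the old and the new version, and apply at most three range additions.
\end{proof}

Any row or column of $\varphi$ can be extracted as an array with $O(1+|\Pi|)$ range additions. Conversely, $\Pi$ and the row and column through any one entry $(p_0,q_0)$ give valid arrays at the same cost:
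\begin{equation}\label{eq:rebuild}
a(p)=\varphi(p,q_0)+2\nu(p,q_0),\qquad b(q)=\varphi(p_0,q)+2\nu(p_0,q)-a(p_0).
\end{equation}

\subsection{Boxes and Tables}

\begin{definition}[Box]
A \emph{box} is a pair $\beta=(I,J)$ of disjoint segments. Its \emph{cells} are the integer pairs $z=(p,q)$ with $0\le p\le|I|$ and $0\le q\le|J|$, ordered coordinatewise. Its \emph{corners} are the least cell $\bot$ and the greatest cell $\top$. We put
\[
\beta(z)=I(0,p]\cup J(0,q].
\]
The cell $z$ is $j$-closed if $\beta(z)$ is, and the box is $j$-closed if its vertex set $I\cup J$ is. For $z=(p,q)\le z'=(p',q')$, the \emph{sub-box} $\beta[z,z']$ is $(I(p,p'],J(q,q'])$.
\end{definition}

We identify the cells of $\beta[z,z']$ with the cells $w$ of $\beta$ in the rectangle $z\le w\le z'$. In the sub-box, such a cell stands for the set $\beta(w)\setminus\beta(z)$. The coordinatewise minimum and maximum of two cells correspond to intersection and union. Hence every rectangle that contains a $j$-closed cell contains a least one and a greatest one.

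\begin{lemma}\label{lem:blocks}
The $j$-closed cells of a box $\beta=(I,J)$ are partitioned into \emph{blocks} $P_1\times Q_1,\dots,P_t\times Q_t$ with $\max P_i<\min P_{i+1}$ and $\max Q_i<\min Q_{i+1}$. Two $j$-closed cells $(p,q)$ and $(p',q')$ lie in the same block if and only if the part of $I$ between $p$ and $p'$ is $j$-closed.
\end{lemma}
\begin{proof}
The last condition defines an equivalence relation on the $j$-closed cells. The set $\beta(p,q)\sd\beta(p',q')$ is $j$-closed. It consists of the part of $I$ between $p$ and $p'$ and the part of $J$ between $q$ and $q'$. If the first part is $j$-closed, then so is the second, and then $(p,q')$ is a $j$-closed cell of the same class. Thus every class is a product.

If $p\le p'$ and $q\ge q'$, then $I(p,p']=\beta(p',q')\setminus\beta(p,q)$ is $j$-closed. So of two inequivalent cells, one is strictly smaller in both coordinates. Finally, let a $j$-closed cell $(p'',q'')$ lie between equivalent cells $(p,q)\le(p',q')$. Then $I(p,p'']=I(p,p']\cap\beta(p'',q'')$ is $j$-closed, so the cell is in their class. Hence the classes do not interleave.
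\end{proof}

Consider a block $P\times Q$ with least cell $(p_0,q_0)$. Write $Z=\beta(p_0,q_0)$, $U=I(p_0,p]$ and $U'=J(q_0,q]$, and let $\nu(p,q)$ be the number of edges of $E_{j-1}$ between $U$ and $U'$. Then
\[
d_{j-1}(\beta(p,q))=d_{j-1}(Z\cup U)+d_{j-1}(Z\cup U')-d_{j-1}(Z)-2\nu(p,q).
\]
This has the form \eqref{eq:monge}. There is one point for each edge of $E_{j-1}$ between $I(\min P,\max P]$ and $J(\min Q,\max Q]$, and its coordinates are the positions of the endpoints. The first of these two segments is $j$-closed. So there are at most $K$ points, and Lemma~\ref{lem:sketch} lists them.

\begin{definition}[Table]
The \emph{$j$-table} of a $j$-closed box $\beta$ represents the function $z\mapsto d_{j-1}(\beta(z))$ on the $j$-closed cells. Each block is stored as in Lemma~\ref{lem:monge}, with the points just described and with coordinates relative to its least cell. The blocks are kept in order in a search tree, with subtree minima and with lazy offsets for coordinates and values.
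\end{definition}

For a vertex $v$, let $\chi_v(z)=1$ if $v\in\beta(z)$, and let $\chi_v(z)=0$ otherwise.

\begin{lemma}\label{lem:table}
Let $\beta$ be a $j$-closed box, and let $z\le z'$ be $j$-closed cells.
\begin{enumerate}
\item[(1)] In $\Otil(1)$ time we can add a constant or $\pm\chi_v$ to the $j$-table of $\beta$, adjust it to the insertion or deletion of an edge of $E_{j-1}\setminus E_j$, or find a minimum entry.
\item[(2)] From the $j$-table of $\beta$ we can compute that of $\beta[z,z']$ in $\Otil(K)$ time.
\item[(3)] From the $j$-tables of $\beta[\bot,z]$ and $\beta[z,\top]$ we can compute that of $\beta$ in $\Otil(K)$ time.
\end{enumerate}
The input tables remain available.
\end{lemma}
\begin{proof}
(1) A non-decreasing $0/1$ function of the cells is $0$ on an initial run of blocks and $1$ on a final run, with at most one block in between. The runs are handled by offsets. For $\chi_v$, the remaining block needs one suffix update.

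An edge $uv$ contributes $\chi_u+\chi_v-2\chi_u\chi_v$ to the table. The product is again a non-decreasing $0/1$ function. On the block where it is not constant, it either equals $\chi_u$ or $\chi_v$, or it is the contribution to $\nu$ of the point for $uv$. Lemma~\ref{lem:monge} covers both cases.

(2) and (3). Let $Z=\beta(z)$. For every cell $w\ge z$,
\[
d_{j-1}(\beta(w))=d_{j-1}(\beta(w)\setminus Z)+d_{j-1}(Z)-2\sum_{uv\in\partial_{j-1}(Z),\ v\notin Z}\chi_v(w).
\]
After listing $\partial_{j-1}(Z)$, we can therefore convert between the values for $\beta$ and the values for a sub-box starting at $z$, using $O(K)$ operations of type (1).

By Lemma~\ref{lem:blocks}, the blocks of a sub-box between $j$-closed cells are the nonempty intersections of the blocks of $\beta$ with its rectangle. So it suffices to split or concatenate the search trees and to rebuild the blocks that contain $z$ or $z'$. For such a block we list its points, extract the row and the column through that cell, and apply \eqref{eq:rebuild} and Lemma~\ref{lem:monge}. In (3), the row and the column through $z$ each consist of a part from the last block of the first table and a part from the first block of the second.
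\end{proof}

We also need to search for zeros. Suppose that a table, possibly modified by (1), has no negative entry. To test whether it has a zero in a rectangle $[p_1,p_2]\times[q_1,q_2]$, add to a temporary version the indicators of $p<p_1$, $p>p_2$, $q<q_1$ and $q>q_2$, and check whether the minimum is $0$. Each indicator is $0$, $\chi_v$ or $1-\chi_v$ for some $v$, so the test takes $\Otil(1)$ time. Binary search then finds the lexicographically first and last zero in a rectangle.

\subsection{Windows and Special Edges}

We now choose the boxes whose tables will be stored. Let $\Gamma=(B,C)$, where $B$ is a word and $C$ is either a word disjoint from $B$ or the empty string. The \emph{pivots} of $\Gamma$ are the pivot of $B$ and, if $C$ is nonempty, the pivot of $C$.

\begin{definition}[Anchored Box]
A sub-box $\Gamma[z,z']$ is \emph{$j$-anchored} in $\Gamma$ if it is $j$-closed, it contains the pivots of $\Gamma$, and no edge of $E_j$ with both endpoints in $B\cup C$ leaves $\Gamma(z)$.
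\end{definition}

Since the sub-box is $j$-closed, no such edge leaves $\Gamma(z')$ either.

\begin{definition}[Window]\label{def:window}
The \emph{windows} $W_j(\Gamma)$, for $j=L,\dots,1$, are sub-boxes of $\Gamma$ or are undefined. Let $W_L(\Gamma)=\Gamma$. Given $W=W_{j+1}(\Gamma)$, proceed as follows.
\begin{enumerate}
\item Let $W'$ be the largest sub-box of $W$ that contains the pivots of $\Gamma$ and contains no endpoint of an edge of $E_j$ leaving the vertex set of $W$.
\item Call a cell $w$ of $W$ \emph{free} if no edge of $E_j$ with both endpoints in $W$ leaves $W(w)$. Free cells are closed under coordinatewise minimum and maximum. Let $z$ and $z'$ be the least and the greatest free cell in the rectangle of $W'$.
\item If $W[z,z']$ contains the pivots of $\Gamma$, set $W_j(\Gamma)=W[z,z']$.
\end{enumerate}
If $W$ is undefined or a step cannot be carried out, then $W_j(\Gamma)$ is undefined.
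\end{definition}

\begin{lemma}\label{lem:window}
If $W_j(\Gamma)$ is defined, then it is $j$-closed, and for $j<L$ its $j$-closed cells are exactly the free cells between $z$ and $z'$. If $\gamma$ is $j$-anchored in $\Gamma$, then $W_j(\Gamma)$ is defined, and $\gamma$ is the sub-box between two of its $j$-closed cells.
\end{lemma}
\begin{proof}
For $j=L$ the claims hold because $E_L$ is empty. Let $j<L$, and let $z\le w\le z'$. The set $W(w)\setminus W(z)$ lies in $W'$, so every edge of $E_j$ that touches it has both endpoints in $W$. As $z$ is free, this set is $j$-closed if and only if $w$ is free. This proves the first claim.

A $j$-anchored box $\gamma$ is also $(j+1)$-anchored, so by induction it is a sub-box of $W$. It is $j$-closed, so it contains no endpoint of an edge of $E_j$ leaving $W$. It also contains the pivots. Thus $W'$ exists and contains $\gamma$. For every cell $w$ of $W$, the set $W(w)$ is the intersection of $\Gamma(w)$ with the vertex set of $W$. Hence the corners of $\gamma$ are free, and they lie between $z$ and $z'$. In particular $W[z,z']$ contains the pivots, and the second claim follows from the first.
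\end{proof}

We cannot afford windows for all pairs of words. The windows of single words tell us which pairs are needed.

\begin{definition}[Special Edges and Linked Words]\label{def:special}
An edge is \emph{special} for a word $B$ if, for some $1\le j<L$, it belongs to $E_j$ and leaves one of the following sets:
\begin{enumerate}
\item[(i)] the longest $(j+1)$-closed prefix of $B$;
\item[(ii)] the window $W=W_{j+1}(B,\emptyset)$, viewed as a segment, if it is defined;
\item[(iii)] the longest $(j+1)$-closed prefix of $W$ that omits the pivot of $B$, or the shortest one that contains it.
\end{enumerate}
Two disjoint words are \emph{linked} if they have a common special edge.
\end{definition}

All these sets are $(j+1)$-closed segments of $B$. By Lemma~\ref{lem:sparse}, $B$ has $O(\log^2n)$ special edges, each with an endpoint in $B$. A vertex lies in $O(\log n)$ words, so each word is linked to $\Otil(1)$ others.

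\begin{lemma}\label{lem:linked}
Let $(I,J)$ be $j$-anchored in a pair of words $\Gamma=(B,C)$. If an edge of $E_j$ joins $I$ and $J$, then $B$ and $C$ are linked.
\end{lemma}
\begin{proof}
Write $(I,J)=\Gamma[z,z']$. Let $i$ be largest such that some edge $g\in E_i$ joins $I$ and $J$. Then $j\le i<L$. The set $I\cup J$ is $(i+1)$-closed and no edge of $E_{i+1}$ joins its two parts, so $I$ is $(i+1)$-closed. An edge inside $B$ that leaves the prefix of $B$ preceding $I$ also leaves $\Gamma(z)$, so it is not in $E_{i+1}$. Thus $(I,\emptyset)$ is $(i+1)$-anchored in $(B,\emptyset)$.

By Lemma~\ref{lem:window}, $I$ lies in $W_{i+1}(B,\emptyset)$. The edge $g$ has one endpoint in $I$ and the other outside $B$. It therefore leaves this window and is special for $B$. By symmetry it is special for $C$.
\end{proof}

The next lemma is the property promised in Theorem~\ref{thm:strings}(a).

\begin{lemma}\label{lem:special}
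Let $1\le j<L$, let $X$ be a $(j+1)$-closed prefix of a word $A$, and let $g\in\partial_j(X)$. Then $g$ is special for $A$ or for a descendant of $A$ that contains both endpoints of $g$.
\end{lemma}
\begin{proof}
In this proof, closed means $(j+1)$-closed. If $g$ leaves the longest closed prefix of $A$, then it is special for $A$. Otherwise that prefix contains both endpoints. Let $X_1$ be the longest closed prefix containing neither endpoint, and let $X_2$ be the shortest one containing both. The closed prefixes of $A$ cut $I=X_2\setminus X_1$ into consecutive parts. There are at least two parts, because $X_1\subsetneq X\subsetneq X_2$. The edge $g$ joins the first part to the last.

Let $B$ be the host of $I$. Since $X_1$ and $X_2$ are closed, $(I,\emptyset)$ is $(j+1)$-anchored in $(B,\emptyset)$. By Lemma~\ref{lem:window}, $I$ lies in $W=W_{j+1}(B,\emptyset)$ and is preceded there by a closed prefix of $W$. So the closed prefixes of $W$ cut $I$ into the same parts. The two prefixes in Definition~\ref{def:special}(iii) end just before and just after the part that contains the pivot of $B$. At least one of them ends strictly inside $I$, and $g$ leaves that one.
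\end{proof}

\subsection{The Algorithm}

We now prove Theorem~\ref{thm:strings}. The \emph{query boxes} are the watched pairs, the boxes $(B,\emptyset)$ for leaves $B$, and the boxes $(\text{reverse of }B',\,B'')$ for words $B=B'B''$. The candidate sets in Theorem~\ref{thm:strings}(b) are exactly the $1$-closed sets $\beta(p,q)$ with $p\ge1$ and $\beta$ a query box. In addition to the sketches, we store
\begin{itemize}
\item for each word $B$, its special edges, and its windows $W_j(B,\emptyset)$ with their $j$-tables;
\item for each ordered pair $(B,C)$ of linked words, the windows $W_j(B,C)$ with their $j$-tables;
\item for each query box $\beta$, with greatest $1$-closed cell $z$, the $1$-table of $\beta[\bot,z]$, modified by adding $M+1$ to the entries with $p=0$.
\end{itemize}
The modification is made by rebuilding the first block. A heap holds the minima of the modified tables. We report its top element, or $\infty$ if that element exceeds $M$.

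Nodes are \emph{processed} one at a time, children before parents. Processing a node computes the first item for its two words, and the second item for the linked pairs that they form with words already processed. The following lemma supplies all new tables.

\begin{lemma}[Assembly]\label{lem:assemble}
Let $\beta=(I,J)$ be a $j$-closed box. Suppose that $I$ and $J$ are given as concatenations of $O(\log n)$ words, each of which is a leaf or is processed. Suppose also that we can test in $\Otil(1)$ time whether a rectangle contains a $j$-closed cell of $\beta$. Then the $j$-table of $\beta$ can be computed in $\Otil(K)$ time.
\end{lemma}
\begin{proof}
In this proof, closed means $j$-closed. Call the given words \emph{pieces}. The \emph{borders} of $I$ are $0$ and the positions at which its pieces end, and likewise for $J$. Starting from $z=\bot$, repeat the following two steps.
\begin{enumerate}
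\item Obtain $\hat z$ by rounding both coordinates of $z$ up to borders, leaving a coordinate unchanged if it is a border. Let $z'$ be the greatest closed cell with $z\le z'\le\hat z$. Stop if $z'=\top$.
\item Let $z''$ be the lexicographically first closed cell with $z''\ge z'$ and $z''\ne z'$. Continue with $z=z''$.
\end{enumerate}
Both cells are found by binary search. By the choice of $z'$, the cell $z''$ exceeds $\hat z$ in some coordinate. Each round therefore passes a border, and there are $O(\log n)$ rounds. By Lemma~\ref{lem:table}(3), it suffices to compute the tables of the sub-boxes $\beta[z,z']$ and $\beta[z',z'']$.

The only closed cells of $\beta[z',z'']$ are its corners. Its table has two entries, and Lemma~\ref{lem:sketch} gives them.

Now let $\gamma=\beta[z,z']=(I',J')$, and suppose first that $I'$ and $J'$ are both nonempty. Each of them starts strictly inside a piece and stays within it. These pieces are not leaves, so the hosts $B$ of $I'$ and $C$ of $J'$ are processed. Moreover $B$ lies within $I$ and $C$ lies within $J$. Hence the prefixes of $B$ and $C$ that precede $I'$ and $J'$ together form the set $\beta(z)\cap(B\cup C)$. Since $z$ and $z'$ are closed, $\gamma$ is $j$-anchored in $(B,C)$.

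If $B$ and $C$ are linked, then Lemmas~\ref{lem:window} and~\ref{lem:table}(2) give the table of $\gamma$ from the stored table of $W_j(B,C)$. If they are not linked, then no edge of $E_j$ joins $I'$ and $J'$, by Lemma~\ref{lem:linked}. In that case $I'$ and $J'$ are both closed. We split $\gamma$ at a closed cell into $(I',\emptyset)$ and $(\emptyset,J')$.

It remains to handle sub-boxes with just one nonempty segment. By the same argument, $(I',\emptyset)$ is $j$-anchored in $(B,\emptyset)$, and its table comes from that of $W_j(B,\emptyset)$. For $(\emptyset,J')$ we obtain the table of $(J',\emptyset)$ in this way. It is a single block without points, so we can transpose it by exchanging its two arrays.
\end{proof}

\paragraph{Sweeping the Levels.}
Let $\Gamma=(B,C)$ be as in Definition~\ref{def:window}, and suppose that all proper descendants of $B$ and $C$ are processed. Every sub-box of $\Gamma$ then has a decomposition as required by Lemma~\ref{lem:assemble}. All cells are $L$-closed, so that lemma gives the $L$-table of $\Gamma$. From it we can run either of two sweeps over $j=L-1,\dots,1$.

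The \emph{window sweep} computes the windows of $\Gamma$ and their tables. Take a temporary version of the $(j+1)$-table of $W=W_{j+1}(\Gamma)$. For each edge of $E_j$ leaving $W$, subtract $\chi_u$, where $u$ is its endpoint in $W$. The entry at a cell $w$ now counts the edges of $E_j$ inside $W$ that leave $W(w)$. Since $W$ is $(j+1)$-closed, every free cell is $(j+1)$-closed and has an entry. So the zeros are exactly the free cells. Searching for zeros yields $W_j(\Gamma)$. By Lemma~\ref{lem:window}, it also provides the test needed to assemble the $j$-table of $W_j(\Gamma)$.

The \emph{prefix sweep} computes, for every $j$, the greatest $j$-closed cell $z_j$ of $\Gamma$ and the $j$-table of $\Gamma[\bot,z_j]$. The $j$-closed cells of $\Gamma$ are exactly the zeros of the $(j+1)$-table of $\Gamma[\bot,z_{j+1}]$. This again yields both $z_j$ and the test needed for assembly.

\paragraph{Operations.}
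To process a node, we run both sweeps on $(B,\emptyset)$ for each of its two words $B$, and list the special edges of $B$. By walking up from the endpoints of these edges, we find the processed words $C$ that are linked to $B$. We then run the window sweep on $(B,C)$ and on $(C,B)$. The table of a new query box is computed by a prefix sweep. The operations are handled as follows.
\begin{itemize}
\item When a root is created, we process it and add its query boxes. When a root is removed, we drop everything that involves its words.
\item When an edge of $E_1$ is updated, we drop everything that involves a node containing one of its endpoints. We update the sketches, process these nodes again bottom-up, and recompute the tables of the dropped query boxes.
\item When any other edge is updated, we update the sketches and apply Lemma~\ref{lem:table}(1) to every stored $1$-table whose box contains one of its endpoints.
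\end{itemize}

\begin{lemma}[Correctness]
The algorithm maintains items (a) and (b) of Theorem~\ref{thm:strings}.
\end{lemma}
\begin{proof}
The data stored for a word or a pair of words is determined by their strings and by the edges incident to them, together with the levels of these edges. It is therefore unaffected by changes elsewhere in the forest, and by updates of edges with no endpoint in these words.

After an update of an edge of $E_1$, all other data is recomputed. An update of an edge outside $E_1$ does not change which sets are $j$-closed for any $j\ge1$. So it changes no window, special edge or link, and no $j$-table with $j\ge2$. The $1$-tables that it does change are adjusted. Hence the stored data is always correct. Item (a) follows from Lemma~\ref{lem:special}, and item (b) follows from the choice of the query boxes.
\end{proof}

\begin{lemma}[Running Time]
The algorithm meets the time bounds of Theorem~\ref{thm:strings}.
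\end{lemma}
\begin{proof}
A sweep takes $\Otil(K)=\Otil(\tau)$ time. Each word occurs in $\Otil(1)$ linked pairs and query boxes, and each vertex lies in $O(\log n)$ words. So every operation runs $\Otil(1)$ sweeps. An update of an edge outside $E_1$ runs none. It adjusts $\Otil(1)$ tables, which are found by walking up from its endpoints. Each table is a separate version, so adjusting it does not affect other tables that share memory with it.

The minimizer is a $1$-closed union of two segments, so Lemma~\ref{lem:sketch} lists its cut. Finally, the factor $K$ arises only from the sizes of sketches and of edge lists, and these are empty while $G$ has no edges.
\end{proof}

\section{Randomized Algorithm with $\Otil(1)$ Update Time}\label{sec:main}

This section derives Theorem~\ref{thm:main} from Theorem~\ref{thm:strings}. A cut $S$ \emph{$2$-respects} a tree on $V$ if at most two edges of the tree leave $S$. Our trees need not be subgraphs of $G$. A \emph{swap} replaces one edge of a tree so that the result is again a tree.

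\subsection{Algorithmic Tools}

\paragraph{Sampling and Disjoint Spanning Trees.}
We use two classical results.

\begin{theorem}[\cite{Kar99}]\label{thm:karger}
Let $0<\eps<1$ and $\lambda\ge1$. Keep each edge of $G$ independently with probability $\rho\ge\min\{1,c\,\eps^{-2}\log n/\lambda\}$, where $c$ is a sufficiently large constant. With high probability, every cut $S$ keeps $(1\pm\eps)\rho\,d(S)$ edges.
\end{theorem}

\begin{theorem}[\cite{NW61}]\label{thm:nw}
Every $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees.
\end{theorem}

\paragraph{Dynamic Spanning Forests.}
The next result applies to multigraphs by passing on one edge from each parallel class.

\begin{theorem}[\cite{KKM13}]\label{thm:kkm}
Starting from an empty graph and after $\Otil(n)$ initialization time, a spanning forest can be maintained in $\Otil(1)$ worst-case time per update. It is correct with high probability over any $\poly(n)$ updates that are independent of the random choices of the algorithm.
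\end{theorem}

\paragraph{Top Trees.}
Consider a tree with a distinguished vertex $r$. A \emph{boundary vertex} of a connected edge set is a vertex of it that equals $r$ or is incident to an edge outside the set. A \emph{point cluster} is a connected edge set with one boundary vertex, and a \emph{path cluster} is one with two. A \emph{top tree} is a binary tree of clusters. Its root is the whole tree, its leaves are the single edges, and each internal cluster is the union of its two children, which share exactly one vertex.

\begin{theorem}[\cite{AHLT05}]\label{thm:top}
A top tree of height $O(\log n)$ can be maintained in $O(\log n)$ worst-case time per swap. A swap removes $O(\log n)$ clusters top-down and creates $O(\log n)$ clusters bottom-up, and all other clusters keep their boundary vertices. In a dynamic forest, top trees also test connectivity and find the heaviest edge or the $i$-th vertex of a path in $O(\log n)$ time.
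\end{theorem}

\subsection{Dynamic Tree Packing}

Let $H$ contain each edge of $G$ independently with probability $\rho=\min\{1,100c\log n/\tau\}$. We maintain a greedy tree packing of $H$, following \cite{TK00,Tho07}. It is remarked in \cite{KK26} that existing tools do this in polylogarithmic worst-case time. We give a proof for completeness.

\begin{lemma}\label{lem:packing}
We can maintain $k=O(\log^2n)$ trees on $V$ so that the following holds with high probability. Every update takes $\Otil(1)$ time and causes $\Otil(1)$ swaps, and only updates of edges of $H$ cause any. Whenever $\tau\le\lambda<2\tau$, every minimum cut of $G$ $2$-respects one of the trees.
\end{lemma}
\begin{proof}
For $e\in H$, let $\ell_i(e)$ be the number of trees among $T_1,\dots,T_i$ that contain $e$. Add a fixed spanning star of dummy edges of weight $k$. For $0\le i<k$, we keep $T_{i+1}$ a minimum spanning tree for the weights $\ell_i$.

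\emph{Maintaining one tree.} In the spirit of \cite{HK99}, for each $t\le k$ we use Theorem~\ref{thm:kkm} to keep a spanning forest $F_t$ of the edges of weight at most $t$. The input of these forests depends only on $H$ and on the earlier trees, so it is independent of their own random choices.

If a non-tree edge is inserted or becomes lighter, we swap it with the heaviest edge on its tree path, provided that this edge is heavier. If a tree edge $e$ is deleted or becomes heavier, we find the least $t$ for which $F_t$ connects its endpoints. If $e$ was deleted or now weighs more than $t$, binary search on this path of $F_t$ finds an edge that joins the two sides of $e$, and we swap it in. This is a lightest replacement. Indeed, a replacement of weight $t'$, together with its tree path, connects the endpoints of $e$ by other edges of weight at most $t'$.

\emph{Number of swaps.} Suppose that an edge $g$ of $H$ is updated. Let $\Delta_i$ be the total absolute change of $\ell_i$ on the other edges, so $\Delta_0=0$. We pass to $T_{i+1}$ the update of $g$ and $\Delta_i$ unit changes of weight. The update of $g$ moves at most one other edge into or out of $T_{i+1}$. A unit change at $e$ either leaves the tree intact, or swaps $e$ with one other edge in the direction that cancels the change of $\ell_{i+1}(e)$. Hence $\Delta_{i+1}\le\Delta_i+1$, and there are $O(k^2)$ operations in total.

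\emph{Minimum cuts.} Let $\tau\le\lambda<2\tau$, let $S$ be a minimum cut of $G$, and let $\lambda_H$ be the edge connectivity of $H$. By Theorem~\ref{thm:karger} with $\eps=0.1$, the graph $H$ is connected, so no dummy edge is used. Moreover, at most $\frac{11}{9}\lambda_H=O(\log n)$ edges of $H$ leave $S$.

Let $\Psi_i=\sum_{e\in H}1.1^{\ell_i(e)}$. Apply Theorem~\ref{thm:nw} to $H$ with every edge doubled. It shows that some spanning tree has weight at most $2\Psi_i/\lambda_H$ under the weights $1.1^{\ell_i(e)}$. The tree $T_{i+1}$ is minimum for these weights too, so $\Psi_{i+1}\le(1+0.2/\lambda_H)\Psi_i$. It follows that $\ell_k(e)\le11\ln M+2.1k/\lambda_H$ for every $e$. The average number of edges of a tree that leave $S$ is thus at most $2.57+O(\log^2n)/k$. This is below $3$ for a suitable $k=O(\log^2n)$.
\end{proof}

\subsection{Fully Dynamic $2$-Respecting Cuts}

\begin{theorem}\label{thm:respect}
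Let $G$ undergo edge updates, and let a tree $T$ on $V$ undergo swaps, with $\poly(n)$ operations fixed in advance. There is a data structure that maintains a value $\eta$ and has the following properties.
\begin{enumerate}
\item[(1)] With high probability, $\eta$ is always $\infty$ or the size of a cut whose edges can be listed in $\Otil(\tau)$ time.
\item[(2)] At any fixed time at which $\tau\le\lambda<2\tau$ and some minimum cut $2$-respects $T$, we have $\eta=\lambda$ with probability at least $1/100$.
\item[(3)] Each edge of $G$ is \emph{sampled} with probability $\Otil(1/\tau)$. With high probability, initialization takes $\Otil(n)$ time, an update of an unsampled edge takes $\Otil(1)$ time, and any other update or swap takes $\Otil(\tau)$ time.
\end{enumerate}
\end{theorem}

We first turn $T$ into a string forest. For $e\in T$, let $X_e$ be the vertex set of the component of $T-e$ that does not contain $r$.

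\begin{lemma}\label{lem:treestrings}
We can maintain a string forest $\cF$, with $O(\log n)$ changes and $\Otil(1)$ time per swap, in which each $X_e$ is a prefix of a word $B_e$. For any two edges $e,f$ of $T$, possibly after exchanging them, one of the following holds:
\begin{enumerate}
\item[(i)] $B_e=B_f$;
\item[(ii)] $B_e$ and $B_f$ are disjoint;
\item[(iii)] $B_f\subseteq B_e$, and $B_f$ is contained in $X_e$ or disjoint from it.
\end{enumerate}
\end{lemma}
\begin{proof}
Attach a pendant edge to every vertex $v\ne r$, and maintain a top tree of the enlarged tree. The pendant edge at $v$ is a point cluster, and we give it the string $v$. Each edge of $T$ is a path cluster, and we give it the empty string. The string of a path cluster is read from one boundary vertex to the other, and is reversed when it is read the other way. For a cluster whose children share the vertex $v$, there are four cases.
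\begin{itemize}
\item Path clusters from $s$ to $v$ and from $v$ to $t$ form a path cluster from $s$ to $t$. Concatenate their strings in this order.
\item A point cluster and a path cluster from $v$ to $t$ form a path cluster from $v$ to $t$. Concatenate their strings in this order.
\item A point cluster and a path cluster from $v$ to $t$ form a point cluster with boundary vertex $t$. Again concatenate in this order.
\item Two point clusters form a point cluster. Concatenate in any order.
\end{itemize}
To obtain $\cF$, discard the clusters with empty strings, and identify a cluster that has only one remaining child with that child. The update bound follows from Theorem~\ref{thm:top}.

By induction, a path cluster from $s$ to $t$ has the following property: for every edge $e$ on the path from $s$ to $t$, the letters on the same side of $e$ as $s$ form a prefix of its string.

For $e\in T$, let $N_e$ be the lowest point cluster that contains $e$. In every lower cluster containing $e$, this edge lies on the path between the boundary vertices. So $N_e$ arises from the third case. Its only boundary vertex is $t$. Hence the side of $e$ away from $t$ lies entirely in $N_e$ and does not contain $r$. Thus $X_e$ is a prefix of the string of $N_e$, and we take this string as $B_e$.

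If $N_e=N_f$ we have (i), and if these clusters share no edge we have (ii). Otherwise we may assume that $N_f$ is a proper descendant of $N_e$. Then $e\notin N_f$, because $N_f$ is a point cluster. Being connected, $N_f$ lies on one side of $e$, which gives (iii).
\end{proof}

We run the data structure $\cD$ of Theorem~\ref{thm:strings} on $G$ and $\cF$, and let it watch all ordered pairs of linked words. This will cover cases (i) and (ii). For case (iii) we derive further string forests from $\cF$.

\paragraph{Derived Forests.}
A \emph{target} of a node of $\cF$ is a word of a descendant node, in either direction, that contains an endpoint of a special edge of one of the two words of the node. Each node has $O(\log^3n)$ targets, which we list in a fixed order. We also fix a default direction for each node.

Fix a height $h\ge1$ and an index $i=O(\log^3n)$. Every node of height $h$ \emph{marks} its $i$-th target, if it has one. Distinct nodes of height $h$ are disjoint. For each word $A$ we define two strings $I_A$ and $J_A$, which partition $A$.
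\begin{itemize}
\item If $A$ has height less than $h$, or has height $h$ and marks nothing, then $I_A=A$ and $J_A$ is empty.
\item If $A$ has height $h$ and marks $C$, then $I_A$ is $A$ with the letters of $C$ deleted. The string $J_A$ is $C$ if $A$ has the default direction, and is the reverse of $C$ otherwise.
\item If $A=A'A''$ has height greater than $h$, then $I_A=I_{A'}I_{A''}$ and $J_A=J_{A'}J_{A''}$.
\end{itemize}
Reversing $A$ reverses both strings.

We maintain a string forest $\cF_{h,i}$ in which $I_A$ and $J_A$, when nonempty, are words for every $A$ of height at least $h$. The creation of a root of height at most $h$ is copied to $\cF_{h,i}$. If this root marks $C$, we then remove the copies of the proper ancestors of $C$ and recreate them without $C$, replacing the parent of $C$ by the sibling of $C$. The creation of a higher root is mirrored by the two concatenations above, with no new node when a factor is empty. The removal of a root undoes these steps.

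Each change of $\cF$ thus causes $O(\log n)$ changes of $\cF_{h,i}$, and the height of $\cF_{h,i}$ is at most that of $\cF$. Special edges change only when an edge in the set $E_1$ of $\cD$ is updated. In that event we act as if the $O(\log n)$ internal nodes containing its endpoints were removed and created again.

On $G$ and $\cF_{h,i}$ we run another copy $\cD_{h,i}$ of Theorem~\ref{thm:strings}, with fresh randomness. The theorem applies because $\cF_{h,i}$ depends only on the input and on the random choices of $\cD$. This copy watches $(I_A,J_A)$ whenever $A$ has height at least $h$ and both strings are nonempty. Any vertex lies in $O(\log n)$ words $A$, so each word is in $O(\log n)$ watched pairs.

We let $\eta$ be the smallest value reported by $\cD$ or by any $\cD_{h,i}$. An edge is \emph{sampled} if it lies in the set $E_1$ of one of these $\Otil(1)$ data structures.

\begin{lemma}[Correctness]
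Properties (1) and (2) of Theorem~\ref{thm:respect} hold.
\end{lemma}
\begin{proof}
Every reported set is a nonempty subset of $V\setminus\{r\}$, which gives (1).

For (2), let $S\subseteq V\setminus\{r\}$ be a minimum cut that $2$-respects $T$. Then $S=X_e$ or $S=X_e\sd X_f$ for tree edges $e,f$. In any one of our data structures, $S$ is $1$-closed with probability at least $(1-\frac1{2\tau})^{2\tau}\ge\frac14$. If $S=X_e$, or if case (i) of Lemma~\ref{lem:treestrings} holds, then $S$ is a segment. In these cases $\cD$ reports $\lambda$ whenever $S$ is $1$-closed.

Otherwise put $X=X_e$, $Y=X_f$, $A=B_e$ and $C=B_f$. We have
\[
|\partial(X)\cap\partial(Y)|=\tfrac12\bigl(d(X)+d(Y)-d(S)\bigr)\ge\lambda/2\ge\tau/2,
\]
and none of these edges leaves $S$. So with probability at least $\frac14(1-e^{-1/4})\ge\frac1{20}$, the set $S$ is $1$-closed in $\cD$ and the set $X$ is not. Assume that this happens. Then $\partial_j(X)=\partial_j(Y)$ for all $j\ge1$. Let $j$ be the largest level at which this edge set is nonempty, and let $g$ be an edge in it. Both $X$ and $Y$ are $(j+1)$-closed, so Theorem~\ref{thm:strings}(a) applies to both.

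In case (ii), the edge $g$ has one endpoint in $A$ and the other in $C$. It is therefore special for both words. Hence $(A,C)$ is watched, $S=X\cup Y$ is a candidate, and $\cD$ reports $\lambda$.

In case (iii), let $B$ be the word that Theorem~\ref{thm:strings}(a) provides for $X$, $A$ and $g$. We claim that $C\subseteq B$, that the letters of $A$ before $B$ are in $X$, and that those after $B$ are not. This is clear if $B=A$. Otherwise $B$ contains both endpoints of $g$, so it meets $X$, $A\setminus X$ and $Y$. As $X$ is a prefix, the claims about the letters follow. Also $B$ meets $C$, and it is not contained in $C$, because $C$ lies inside $X$ or outside it. Thus $C\subseteq B$.

Let $h$ be the height of $B$. We have $h\ge1$, since otherwise $B=A$ would be a single vertex and $X=Y$. The word $C$ contains an endpoint of $g$, so both directions of $C$ are targets of the node of $B$. Choose $i$ so that $J_B=C$ if $C\cap X=\emptyset$, and so that $J_B$ is the reverse of $C$ if $C\subseteq X$. In the first case $S\cap C=Y$, and in the second $S\cap C=C\setminus Y$. Either way, $S\cap C$ is a prefix of $J_B$.

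Outside $C$, the sets $S$ and $X$ agree. So $S\cap I_A=X\cap I_A$ is a prefix of $I_A$. By the claim, the marked words that precede $J_B$ in $J_A$ lie in $S$, and those that follow it avoid $S$. So $S\cap J_A$ is a prefix of $J_A$. Therefore $S$ is a segment of $\cF_{h,i}$, or is the union of two nonempty prefixes of a watched pair. The choice of $(h,i)$ is independent of the samples of $\cD_{h,i}$. With conditional probability at least $1/4$, the set $S$ is $1-$closed there, and then $\cD_{h,i}$ reports $\lambda$.

The overall probability is at least $1/80$, minus the inverse polynomial probability that some data structure fails.
\end{proof}

\begin{lemma}[Running Time]
Property (3) of Theorem~\ref{thm:respect} holds.
\end{lemma}
\begin{proof}
There are $\Otil(1)$ data structures, so an edge is sampled with probability $\Otil(1/\tau)$. An update of an unsampled edge changes no forest and no watched pair, and takes $\Otil(1)$ time in each data structure. Any other update or swap causes $\Otil(1)$ operations, each of which takes $\Otil(\tau)$ time. Initialization consists of $\Otil(n)$ operations on a graph without edges.
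\end{proof}

\subsection{The Algorithm}\label{sec:final}

An \emph{instance} with parameter $\tau$ consists of the tree packing of Lemma~\ref{lem:packing} and, for each of its trees, the data structure of Theorem~\ref{thm:respect} with fresh randomness. Its value is the least of the values $\eta$. For every power of two $\tau\le M$, we run $\Theta(\log n)$ independent instances.

An instance is fast only in expectation. We obtain a worst-case bound with the queueing method of Bernstein, Forster and Henzinger \cite{BFH19}. Each instance has a queue of pending updates. When $G$ is updated, we append the update to every queue and let every instance work for at most $b$ steps, where $b=\Otil(1)$ is chosen below. An instance is \emph{current} if it has no unfinished work. We also test whether $G$ is connected, using Theorem~\ref{thm:kkm}. If it is not, we report $0$. Otherwise we report the least value of a current instance. The worst-case update time is $\Otil(1)$ by construction.

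\begin{lemma}[Correctness]
For a suitable $b=\Otil(1)$, all reported values are correct with high probability.
\end{lemma}
\begin{proof}
Fix an instance. Let $Z_t=1$ if the edge of the $t$-th update belongs to its graph $H$ or is sampled in one of its data structures, and let $Z_t=0$ otherwise. The updates are fixed in advance, so $\mathbb E[Z_t]=\Otil(1/\tau)$ for insertions and deletions alike. With high probability, for every $t$ the $t$-th update needs at most $c_t=w(1+\tau Z_t)$ steps, where $w=\Otil(1)$. We have $\mathbb E[c_t]\le w'$ for some $w'=\Otil(1)$.

Suppose that these bounds hold and that the instance is not current at time $t$. Let $t-s$ be the last time at which it was current. The costs of the last $s$ updates then sum to more than $bs$. Choose an integer $a$ with $s\le2^a<2s$. The costs of the last $\min\{t,2^a\}$ updates sum to more than $b2^{a-1}$. For a fixed $a$, Markov's inequality bounds the probability of this by $2w'/b$. There are $O(\log n)$ values of $a$, so for a suitable $b=O(w'\log n)$ the total probability is at most $1/200$.

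With high probability, no current instance ever has a value below $\lambda$. Now fix a time at which $\lambda\ge1$, and take the power of two $\tau$ with $\tau\le\lambda<2\tau$. By Lemma~\ref{lem:packing} and Theorem~\ref{thm:respect}, each instance with this parameter is current and has value $\lambda$ with probability at least $\frac1{100}-\frac1{200}-\frac1{\poly(n)}$. These instances are independent, so with high probability one of them succeeds. A union bound over all times completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For an initial graph with $m$ edges, we initialize on the empty graph in $\Otil(n)$ time and insert the edges one by one. To allow arbitrarily many updates, we start a fresh copy of the whole algorithm every $M$ updates. During its first $M$ updates, the copy is initialized and loaded with the current edges in the background, at a cost of $\Otil(1)$ per update. Deletions of edges that are already loaded are passed on to it. It answers for the next $M$ updates and is then abandoned. Each copy sees $O(M)$ updates, so the analysis above applies.
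\end{proof}

To list a minimum cut of a connected graph, we use the current instance with the smallest $\tau$ among those of value $\lambda$. With high probability it has $\tau\le\lambda$, so listing takes $\Otil(\lambda)$ time.

Now consider an adaptive adversary who makes $\poly(n)$ updates and sees only the reported values. Fix its random bits. The updates that it makes when all answers are correct form one fixed sequence. With high probability the algorithm is correct on this sequence, and in that event the actual interaction follows it.

\begin{proof}[Proof of Corollary~\ref{cor:weighted}]
Let $\lambda$ be the weight of a minimum cut, and let $\Lambda=\lceil4c\,\eps^{-2}\log n\rceil$. For $i=0,1,\dots,O(\log n)$, form a multigraph $G_i$ by replacing each edge of weight $w$ with $\min\{\Lambda,\mathrm{Bin}(w,2^{-i})\}$ parallel edges. This number is generated from at most $\Lambda$ geometric random variables. Maintain the edge connectivity $\lambda_i$ of each $G_i$ by Theorem~\ref{thm:main}, and report $2^i\lambda_i$ for the least $i$ with $\lambda_i<\Lambda$. An update takes $\Otil(\Lambda)$ time.

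Capping multiplicities at $\Lambda$ does not change $\min\{\Lambda,\lambda_i\}$. If $\lambda<\Lambda$, the answer is therefore exact. Otherwise let $i^*$ be least with $2^{-i^*}\lambda<\Lambda/2$. For all $i\le i^*$ we have $2^{-i}\lambda\ge\Lambda/4$, so Theorem~\ref{thm:karger} applies to the uncapped samples. It gives $\lambda_{i^*}<\Lambda$. Hence the chosen index is at most $i^*$, and the answer is $(1\pm\eps)\lambda$.
\end{proof}

\section{Concluding remarks and open problems}

We have shown that exact edge connectivity can be maintained in polylogarithmic worst-case time in unweighted multigraphs. The central fact was that the cuts avoiding a random sample can be assembled from a few stored pieces after every change of a spanning tree. Two questions remain.

\begin{itemize}
\item[(1)] \emph{Is there a deterministic algorithm with $n^{o(1)}$ update time for every value of $\lambda$?} Our windows are defined through random samples, and we do not know a deterministic substitute. An intermediate goal is to list a minimum cut against an adaptive adversary within our time bounds.
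\item[(2)] \emph{How small can the exponent of the logarithm be?} Ours is a large constant, which we have not tried to optimize.
\end{itemize}

\end{document}
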